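\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\fv}{\mathfrak v}
\newcommand{\sk}{\mathsf k}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Part}[2]{\par\smallskip\noindent\textbf{Part #1} (#2)\textbf{.} }

\title{Global Stability of Kelvin--Helmholtz Vortex Sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
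\maketitle

\begin{abstract}
Two ideal fluids of infinite depth slide past each other in three dimensions,
under gravity and surface tension. By Kelvin's criterion, their flat interface
is linearly stable below a critical relative speed. We prove that it is
globally nonlinearly stable for every relative speed up to $93\%$ of the
critical one, and for every density ratio with the heavier fluid below. Small,
smooth, localized perturbations exist for all time, stay bounded in the Sobolev
space of the data, and scatter. The shear destroys rotation invariance, the
linear decay is not integrable, and there are quadratic space-time resonances.
The proof uses no vector fields. It rests on an exact description of these
resonances and on a smoothing estimate for the resonant interactions, which
holds because the characteristic surface is not a translation surface.
\end{abstract}

{\small\tableofcontents}

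\section{Presentation of the problem and main result}

A jump of tangential velocity between two ideal fluids is the classical source
of the Kelvin--Helmholtz instability. Kelvin \cite{Kelvin} found that gravity
and surface tension together suppress it at the linear level, as long as the
jump stays below an explicit threshold. Stability for the nonlinear equations,
over all times, is a different matter: the problem is quasilinear, has no
dissipation, and has many three-wave resonances. Li, Roulley and Scrobogna
\cite{LRS} recently showed that, in Kelvin's stable regime, perturbations of
size $\ve$ live for a time of order $\ve^{-1}$. Our aim is to prove global
stability, for shears that are not assumed to be small.

Let $\Omega^\pm(t)=\{(x,x_3)\in\R^2\times\R:\pm(x_3-\eta(t,x))>0\}$ be filled
with fluids of densities $\rho^->\rho^+\ge0$, and let $g,\sigma>0$. The
equations are
\begin{equation}\label{euler}
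\left\{\begin{aligned}
&\rho^\pm(\partial_t\bm u^\pm+\bm u^\pm\cdot\nabla\bm u^\pm)
 =-\nabla p^\pm-\rho^\pm g\bm e_3,\quad
 \operatorname{div}\bm u^\pm=0,\quad\operatorname{curl}\bm u^\pm=0
 &&\text{in }\Omega^\pm(t),\\
&\eta_t=\bm u^\pm\cdot(-\nabla\eta,1),\qquad
 p^--p^+=-\sigma\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}
 &&\text{on }x_3=\eta,\\
&\bm u^\pm\to V^\pm\bm e_1&&\text{at infinity}.
\end{aligned}\right.
\end{equation}
Kelvin's condition is $\mathsf W<1$, where
\[
\mathsf W=\frac{\rho^+\rho^-}{\rho^++\rho^-}\,
\frac{|V^+-V^-|^2}{2\sqrt{\sigma g(\rho^--\rho^+)}}
\]
is the Atwood--Weber number of \cite{LRS}. After a change of units and a
Galilean transformation,
\[
\rho^++\rho^-=\sigma=g(\rho^--\rho^+)=1,\qquad
\rho^+V^++\rho^-V^-=0,\qquad
\kappa:=\sum_\pm\rho^\pm(V^\pm)^2=2\mathsf W .
\]
Write $\bm u^\pm=V^\pm\bm e_1+\nabla\phi^\pm$, and let $\psi$ be the trace of
$\rho^-\phi^--\rho^+\phi^+$ on the interface. For $\xi=(\xi^1,\xi^2)$ set
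\begin{equation}\label{defu}
\fv(\xi)=1+|\xi|^2-\kappa\frac{(\xi^1)^2}{|\xi|},\qquad
\Lambda(\xi)=\sqrt{|\xi|\fv(\xi)},\qquad
u=\fv(D)^{1/2}\eta+i|D|^{1/2}\psi .
\end{equation}
The linearized system is $\partial_tu+i\Lambda(D)u=0$.

\subsection{Functional setting}

In exponents, $C$ and $c$ denote large and small positive constants that depend
only on $\kappa$ and may change from line to line. We fix
\[
1/s\ll\delta_0\ll\delta\ll\gamma\ll\beta\ll\nu\ll1,\qquad p=1/\gamma,\qquad
s=3k/2,\quad k\in\mathbb N.
\]
Each parameter is small in terms of $c$, $C$ and those to its right. Implicit
constants may depend on these parameters and on the physical ones.

The numbers $M\in2^{\mathbb Z}$ and $N,L,T\in2^{\mathbb N}$ are dyadic. We write
$\dot P_M$ and $P_N$ for the homogeneous and inhomogeneous Littlewood--Paley
projections, and $f=\sum_Lf_L$ for a smooth decomposition in physical space into
the regions $\jp x\sim L$. Let $w=\jp{x/T}$, let $m_0$ be a large absolute
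constant, and define
\[
\|u\|_Z=\||D|^{-1/2}u\|_{W^{m_0,p}},\qquad
\|u\|_{Z_T}=\sum_M\jp M^{m_0}\|w^{3/10}\dot P_Mu\|_{4}.
\]
Bernstein's inequality gives
$\sum_MM^{-1/2}\jp M^{m_0-1}\|\dot P_Mu\|_\infty\les\|u\|_Z\les\|u\|_{H^s}$.

Let $\mathbb B$ be the unit disc, let
$A_L=\{||\xi|-\sqrt2|\le L^{-\gamma/2}/10\}$, and let $A_L^*$ be the annulus of
twice this width. Profiles are measured in the norm
\begin{equation}\label{F}
\|f\|_\F=\sup_L\Big(L^{\frac12-10\delta}\|f_L\|_2
+L^{\frac12+\nu}\|\widehat{f_L}\|_{L^2(\R^2\setminus A_L)}
+L^{-\beta}\|\widehat{f_L}\|_{L^\infty(\mathbb B)}
+L^{-30\beta}\|\widehat{f_L}\|_\infty\Big).
\end{equation}
Note that $\|\jp x^{1/3}f\|_2\les\|f\|_\F\les\|\jp xf\|_2$.

\subsection{Main result}

\begin{theorem}[Global stability and scattering]\label{main}
Assume $\mathsf W<\sqrt3/2$. For every sufficiently large
$s\in\frac32\mathbb N$ there is $\ve_0>0$ such that, if
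\[
\|u_0\|_{H^s}+\|\jp xu_0\|_{L^2}\le\ve\le\ve_0,
\]
then \eqref{euler} has a unique global solution $u\in C(\R;H^s)$ with
$u(0)=u_0$, in the class of Theorem~\ref{local} below. It satisfies
\[
\sup_{t\in\R}\Big(\|u(t)\|_{H^s}+\jp t^{1/5}\|u(t)\|_{W^{2,\infty}}\Big)
+\|u\|_{L^2(\R;W^{2,\infty})}\les\ve .
\]
Moreover, there are $f_\pm\in H^s$ such that $e^{it\Lambda}u(t)\to f_\pm$ in
$H^{s'}$ as $t\to\pm\infty$, for every $s'<s$.
\end{theorem}

\begin{rem}[The range of shears]
The number $\mathsf W$ is quadratic in $|V^+-V^-|$. The theorem therefore covers
all relative speeds below $(3/4)^{1/4}>0.93$ times Kelvin's critical speed. This
is the range in which the group velocity $\nabla\Lambda$ has no zero. We do not
treat the remaining window $\sqrt3/2\le\mathsf W<1$, in which the geometry
changes. For instance, by \eqref{det}, at $\mathsf W=5\sqrt2/8$ the Hessian of
$\Lambda$ degenerates at a space-time resonant frequency.
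\end{rem}

We take the local theory from the main well-posedness theorem of \cite{LRS}. Up
to the change of units and of frame, the potential used there is $2\psi$.

\begin{theorem}[Li, Roulley and Scrobogna]\label{local}
Let $\mathsf W<1$ and let $s$ be large. Every datum $(\eta,\psi)$ of
sufficiently small norm $\ve$ in $H^{s+1}\times H^{s+1/2}$ generates a unique
classical solution, continuous with values in that space, on a time interval of
length $\gtrsim\ve^{-1}$ centered at zero.
\end{theorem}

\subsection{Ideas of the proof}

\paragraph{The resonances.} The Hessian of $\Lambda$ degenerates on a curve
whose shape depends on the shear. The decay of linear waves is therefore not
integrable, and we do not try to find its rate. We do determine the space-time
resonances. A reverse triangle inequality reduces the question to one dimension,
and shows that they are only the second harmonics $\xi+\xi\to2\xi$ with
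$|\xi|=1/\sqrt2$. Their output is the reason for the annuli $A_L$ in \eqref{F}.

\paragraph{Smoothing of resonant interactions.} A localized wave acts on the
other waves through a Radon transform along resonance curves. At times $t\sim T$
this transform gains a power of $T$, unless the graph of $\Lambda$ contains the
sum of two curves. An algebraic argument excludes this. Any positive gain is
enough, because \eqref{F} sits at the trace exponent $1/2$. The cubic terms need
an essentially sharp $L^4_{t,x}$ bound, which follows from the simple vanishing
of $\det\nabla^2\Lambda$.

\paragraph{The energy estimate.} We differentiate the Lagrangian form of the
equations in time. At frequency $N$, the cubic part of the energy increment is
then $N^{-3/2}$ times a form of the same type as the quadratic nonlinearity. The
quasilinear terms make the $X^{0,1/2}$ norm of the solution larger than its
energy norm by $N^{3/4}$, and the two effects cancel. One trilinear estimate thus
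controls both the $X^{0,1/2}$ norm and the energy.

\subsection{Previous results}

\subsubsection{The one-phase problem}
When $\rho^+=0$ one has $\kappa=0$. In three dimensions, global solutions were
constructed by Germain, Masmoudi and Shatah and by Wu for gravity waves
\cite{GMS1,Wu}, and in \cite{GMS2} for capillary waves; see the survey \cite{IP}.
Ifrim, Pineau and Tataru \cite{IPT} have just removed the localization assumption
for gravity waves, which have no nontrivial three-wave resonances.

The closest result is the theorem of Deng, Ionescu, Pausader and Pusateri
\cite{DIPP} on gravity-capillary waves. Its proof propagates many powers of the
rotation field, which is not a symmetry when $\kappa>0$. We owe to \cite{DIPP}
three ideas: a profile norm that is weaker near the resonant outputs, $TT^*$
estimates on the resonant set, and the depletion of the energy increment near that
set. We also use normal forms \cite{Shatah}, space-time resonances
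\cite{GMS1,BG}, and Bourgain's spaces \cite{Bourgain}. That finite type implies
smoothing and $L^p$ improvement for Radon transforms is a principle from
\cite{CNSW}; we prove the quantitative version that we need.

\subsubsection{The two-phase problem}
Without surface tension, vortex sheets are ill-posed in Sobolev spaces \cite{CO},
although special analytic solutions are global \cite{DR}. With surface tension,
local well-posedness is proved in \cite{Ambrose,AM,CCS,SZ}. Lannes \cite{Lannes}
obtained a nonlinear form of Kelvin's criterion governing the time of existence.
Like ours, his energy contains time derivatives. The variational structure is
described in \cite{BB}. Murgante, Roulley and Scrobogna \cite{MRS} proved almost
global existence near circular sheets in two dimensions, and \cite{LRS} gives the
lifespan $\ve^{-1}$ for \eqref{euler}, without localization, whenever
$\mathsf W<1$. We know of no earlier global stability theorem for \eqref{euler}
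with $\mathsf W>0$.

\subsection{Structure of the paper}
Section~\ref{s2} derives the equation for $u$ and the energy identity.
Section~\ref{s3} studies $\Lambda$, and Section~\ref{s4} contains the estimates
for free waves. Section~\ref{s5} propagates the norm \eqref{F}.
Section~\ref{s6} closes the energy estimate and proves Theorem~\ref{main}.

\section{Recasting \texorpdfstring{\eqref{euler}}{the system} as a scalar
dispersive equation}\label{s2}

We need only rough information on the terms of degree three and higher, and the
symbol of the quadratic terms.

\begin{definition}[Order of a series]\label{order}
A series $A=\sum_{n\ge d}A_n(u,\dots,u)$ of real-multilinear, translation
invariant operators has \emph{order $m$} if, for some $K$,
\begin{equation}\label{ord}
\|w^\theta A_n(u_1,\dots,u_n)\|_q\le
K^nN_1^m\prod_{j\ge2}N_j^{C}\prod_{j\ge1}\|w^{\theta_j}u_j\|_{q_j}.
\end{equation}
Here $u_j$ has spectrum in the block $N_j$, and the arguments are labelled so
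that $N_1$ is the largest frequency and $N_2$ the next. The exponents lie in
$[p',p]\cup\{\infty\}$ and satisfy $1/q=\sum1/q_j$. In this definition only, the
exponent $\infty$ stands for $L^p\cap L^\infty$. Finally $\theta_j\ge0$ and
$\theta=\sum\theta_j\le3/5$, with $\theta=0$ if $q<2$ and $\theta_j=0$ if
$q_j=\infty$.
\end{definition}

For the series below, the exponent $C$ in \eqref{ord} is absolute, and in
particular independent of $s$. We take $m_0$ much larger than it. If
$\|u\|_{H^s}$ is small, summation gives
\begin{equation}\label{tame}
\|A(u)\|_{H^{s-m}}\les\|u\|_Z^{d-1}\|u\|_{H^s}\qquad(m\le s+1).
\end{equation}
Indeed, either the output has frequency $\sim N_1$, or $N_1\les nN_2$. For
$m\le4$ we also get
\begin{equation}\label{holder}
\begin{gathered}
\|A(u)\|_p\les\|u\|_Z^d,\qquad
\|w^{3/10}A(u)\|_4\les\|u\|_{Z_T}\|u\|_Z^{d-1},\\
\|w^{3/5}A(u)\|_2\les\|u\|_{Z_T}^2\|u\|_Z^{d-2}\ \ (d\ge2),\qquad
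\|A(u)\|_{p'}\les\|u\|_{Z_T}^2\|u\|_{H^s}\ \ (d\ge3).
\end{gathered}
\end{equation}
The last bound uses
$\|\dot P_Mu\|_{3p'}\les M^{2/(3p)}\|\dot P_Mu\|_4^{2/3}\|\dot P_Mu\|_2^{1/3}$.

Given signs $\iota_j$, and writing $u^+=u$, $u^-=\bar u$, we set
\[
\Phi=\sum_{j=1}^3\iota_j\Lambda(\xi_j),\qquad
q(u_1,u_2,u_3)=\int_{\xi_1+\xi_2+\xi_3=0}q\,\prod_{j=1}^3
\widehat{u_j^{\iota_j}}(\xi_j).
\]
Sums over the signs are left implicit. On a block $|\xi_j|\sim M_j$, the notation
$q=O(B)$ includes derivatives. Taking the smallest and the largest frequency as
coordinates, each derivative costs $M_{\min}^{-1}$ or $M_{\max}^{-1}$
respectively.

\begin{definition}[Admissible symbol]\label{adm}
A symbol $q$ is \emph{admissible} if:
\begin{itemize}
\item[(S1)] $q=O(M_{\min}^{1/2}M_3^{1/2}\jp{M_{\max}}^C)$ on every block;
\item[(S2)] if $M_2\sim M_3\sim N\gg1$ and $M_1=M\le N^{1/10}$, then
$q=O(N\jp M^C)$ and
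\[
q=N^{1/2}(q_0+\Phi q_1),\qquad q_0=O(\jp M^C),\qquad q_1=O(M^{-1/2}\jp M^C),
\]
with $q_0=0$ when $\iota_2=\iota_3$.
\end{itemize}
\end{definition}

\begin{prop}[Equation and energy identity]\label{struct}
Let $u$ be a solution that is small in $C(I;H^s)$.
\begin{enumerate}
\item One has
\begin{equation}\label{eq}
(\partial_t+i\Lambda)u=\N(u)=\Q(u,u)+\mathcal C(u).
\end{equation}
The series $|D|^{-1/2}\N$ has order $1$, and $\mathcal C$ collects the terms of
degree at least three. The form $\int\Q(u,u)\bar v$ equals $q(u,u,v)$ with $q$
admissible.
\item There is an energy $E(t)$ with
$|E-\frac12\|\Lambda^ku\|_2^2|\les\|u\|_{H^s}^3$ and
\begin{equation}\label{dE}
\frac{dE}{dt}=\sum_{N_2\sim N_3}N_3^{2s-\frac32}\,
q_{N_2,N_3}(u,P_{N_2}u,P_{N_3}u)+O\big(\|u\|_Z^2\|u\|_{H^s}^2\big).
\end{equation}
The symbols are uniformly admissible and supported in
$|\xi_1|\les|\xi_2|\sim|\xi_3|$. The part of the sum where $|\xi_1|\ge M\ge1$ is
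$O(\|P_{\gtrsim M}u\|_Z\|u\|_{H^s}^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
\Part1{The Lagrangian}
Let $\mathcal M(\eta)$ be the inverse of the Dirichlet--Neumann operator of
$\{x_3<\eta\}$. Put $D_\pm=\partial_t+V^\pm\partial_1$ and
$\varphi^\pm=\mathcal M(\mp\eta)D_\pm\eta$. By the kinematic condition the trace
of $\phi^\pm$ is $\mp\varphi^\pm$, so $\psi=\sum\rho^\pm\varphi^\pm$. Bernoulli's
law and the pressure jump give $\psi_t=F$, where
\begin{gather*}
F=-\sum_\pm\rho^\pm(V^\pm\partial_1\varphi^\pm\mp B^\pm)-\eta
+\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}},\\
B^\pm=\frac12|\nabla\varphi^\pm|^2
-\frac{(D_\pm\eta\mp\nabla\eta\cdot\nabla\varphi^\pm)^2}{2(1+|\nabla\eta|^2)} .
\end{gather*}
Zakharov's formula \cite{Zakharov} says that the shape derivative of the kinetic
energy of the lower fluid, at fixed trace and unit density, is $B^-$. The upper
fluid is treated by reflection. Hence $\psi=\partial\mathscr L/\partial\eta_t$
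and $F=\partial\mathscr L/\partial\eta$, where
\[
\mathscr L(\eta,\eta_t)=\frac12\sum_\pm\rho^\pm
\jp{D_\pm\eta,\mathcal M(\mp\eta)D_\pm\eta}
-\int\Big(\frac{\eta^2}2+\sqrt{1+|\nabla\eta|^2}-1\Big).
\]

\Part2{Layer potentials}
Let $\Delta_z\eta(x)=(\eta(x)-\eta(x-z))/|z|$. The single layer
$\frac1{2\pi}\int\mu(y)|\bm x-(y,\eta(y))|^{-1}dy$ has trace
$(|D|^{-1}+\mathcal J_0)\mu$. By the jump relation, its Neumann datum from below
is $(1+\nabla\cdot\mathcal J)\mu$. Here
\begin{align*}
\mathcal J_0\mu&=\frac1{2\pi}\int\frac1{|z|}
\Big(\frac1{\sqrt{1+(\Delta_z\eta)^2}}-1\Big)\mu(x-z)\,dz,\\
\mathcal J\mu&=\frac1{2\pi}\int\frac z{|z|^2}\,
\frac{\Delta_z\eta}{\sqrt{1+(\Delta_z\eta)^2}}\,\mu(x-z)\,dz .
\end{align*}
Therefore
\begin{equation}\label{NtD}
\mathcal M(\eta)-|D|^{-1}
=(\mathcal J_0-|D|^{-1}\nabla\cdot\mathcal J)(1+\nabla\cdot\mathcal J)^{-1}.
\end{equation}
Both $\mathcal J_0$ and $\mathcal J$ expand, with bounded coefficients, into the
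operators
\[
I_n\mu=\int\frac{o(z/|z|)}{|z|}\prod_{j=1}^n\Delta_zh_j\;\mu(x-z)\,dz .
\]
The function $o$ is $1$ or a coordinate, and it is a coordinate when $n=1$. If
$h_j$ has frequency $N_j$ and $q_0<\infty$, we claim that, with the exponents of
Definition~\ref{order},
\begin{equation}\label{block}
\|w^\theta I_n\mu\|_q+\|w^\theta\nabla I_n\mu\|_q\le
K^n\|w^{\theta_0}\mu\|_{q_0}\prod_{j=1}^nN_j^{3/2}\|w^{\theta_j}h_j\|_{q_j}.
\end{equation}
We compute $\nabla I_n$ by differentiating the kernel with $x-z$ fixed. For
$|z|\gtrsim1$, expand the differences. Each term is a product of translates,
integrated against either a kernel $O(\jp z^{-3})$ or a truncated Riesz kernel.
The first kernel is integrable against $\jp z^{3/5}$. The second acts on a single
product, and is bounded because $w^{\theta q}$ is an $A_q$ weight. For
$|z|\les1$, replace each $\Delta_zh_j$ by $\nabla h_j(x)\cdot z/|z|$. This gives
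products of the $\nabla h_j$ with a Calder\'on--Zygmund multiplier applied to
$\mu$. Each replacement has an error $O(|z|^{1/2}N_j^{3/2})$ relative to the norm
of $h_j$, so the errors are absolutely integrable. This proves \eqref{block}.

When $q_0=\infty$ we work in $W^{1,p}$, at the cost of one derivative on the
factors contained in $\mu$. This is allowed in \eqref{ord} unless $\mu$ contains
the factor of highest frequency. In that case either $N_1\les nN_2$ and the cost
is again allowed, or $\mu$ has spectrum in $|\xi|\sim N_1$, where the multipliers
are bounded on $L^\infty$.

Since \eqref{block} loses nothing on $\mu$, it can be iterated in Neumann series.
Regard $\jp D\eta$ and $\jp D^{-1/2}\eta_t$ as the arguments. By \eqref{NtD},
$\nabla\varphi^\pm$ has order $1/2$, the difference $\psi-|D|^{-1}\eta_t$ has
order $-1/2$, and $F$ has order $1$. The linear part of $F$ is $-\fv(D)\eta$. A
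further Neumann series solves for $\eta_t$ and gives $\eta_t=|D|(\psi+A(u))$, with
$A$ of order $-1/2$ and $d=2$. This proves \eqref{eq} and the statement on the
order of $\N$.

\Part3{The quadratic symbol}
The term of $\jp{\mu,\mathcal M(\eta)\mu}$ that is linear in $\eta$ is
$\int\eta(\mu^2-|\nabla|D|^{-1}\mu|^2)$. On waves $e^{i(\tau_jt+\xi_j\cdot x)}$,
the cubic part $\mathscr L_3$ of $\mathscr L$ therefore has a symbol proportional
to
\[
\mathfrak l=\sum_\pm\pm\rho^\pm\sum_{i<j}\omega_i^\pm\omega_j^\pm
(1+\hat\xi_i\cdot\hat\xi_j),\qquad
\omega_j^\pm=\tau_j+V^\pm\xi_j^1,\qquad\hat\xi=\xi/|\xi| .
\]
The cubic part of the Hamiltonian is $-\mathscr L_3(\eta,|D|\psi)$. Hence $q$ is
a constant times $\Lambda(\xi_3)\,\mathfrak l\prod_j\fv(\xi_j)^{-1/2}$, evaluated
at $\tau_j=-\iota_j\Lambda(\xi_j)$. Property (S1) follows from two bounds:
$\omega_j^\pm=O(M_j^{1/2}\jp{M_j})$, and
$1+\hat\xi_i\cdot\hat\xi_j=O(M_{\min}^2/M_{\max}^2)$ for the two largest
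frequencies.

In the setting of (S2) we omit the factors $\jp M^C$. Then
$\mathfrak l=O(N^{3/2})$, and $q=O(N)$. If $\iota_2=\iota_3$, then
$|\Phi|\sim N^{3/2}$ and we take $q_0=0$. If $\iota_2=-\iota_3$, then
$\omega_2^\pm+\omega_3^\pm=O(N^{1/2})$, so
\begin{equation}\label{lead}
\mathfrak l=O(M^{-1/2}N^{1/2})\,\xi_1\cdot\xi_2+O(N).
\end{equation}
Moreover $\xi_1\cdot\xi_2=\frac23\iota_3|\xi_2|^{1/2}\Phi+O(M^{1/2}N^{1/2})$,
since $\nabla\Lambda(\xi_2)=\frac32|\xi_2|^{-1/2}\xi_2+O(N^{-1/2})$. This gives
(S2).

\Part4{Time derivatives}
If $A$ has order $m>0$, then $\partial_tA(u)$ has order $m+3/2$, with the same
exponent $C$ in \eqref{ord}. To see this, replace one argument by the block $N'$
of $-i\Lambda u+\N$. Let $N''\gtrsim N'/n$ be the largest frequency inside this
block. The new factor $(N'')^{3/2}$ accounts for the increase of the order. If
$N''$ is the largest frequency overall and the largest other argument has
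frequency $N_a\ge N'$, use $N_a^m(N')^C\le(N'')^mN_a^C$. In the other cases use
$N'\les nN''$. It follows that $\eta_j:=\partial_t^j\eta$ has order $3j/2-1$.

\Part5{The energy}
Let $h=\eta_k$. Denote by $\psi'[h]$ and $F'[h]$ the derivatives of
$\psi(\eta,\eta_t)$ and $F(\eta,\eta_t)$ in the direction $(h,h_t)$. Applying
$\partial_t^k$ to $\psi_t=F$ gives
\[
\partial_t(\psi'[h])-F'[h]=S:=(\partial_t^kF-F'[h])
-\partial_t(\partial_t^k\psi-\psi'[h]).
\]
Inside each of the two parentheses, no factor receives all $k$ derivatives. If
$N_2\le N_1$ and $j\le k-1$, then
$N_1^{3j/2}N_2^{3(k-j)/2}\le N_1^{3(k-1)/2}N_2^{3/2}$. Hence $S$ has order
$s-1/2$.

The left-hand side is the Euler--Lagrange expression of the second variation
$\ell=\frac12\jp{h_t,\psi'[h]}+\frac12\jp{h,F'[h]}$. Its energy
$E=\jp{h_t,\psi'[h]}-\ell$ therefore satisfies
\begin{equation}\label{dE0}
\frac{dE}{dt}=\jp{h_t,S}-\frac12\jp{h_t,\psi''[\eta_1,h]}
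-\frac12\jp{h,F''[\eta_1,h]}.
\end{equation}
At the regularity $(h,h_t)\in H^1\times H^{-1/2}$, this identity is justified by
mollification in time and Friedrichs' lemma. In every pairing the orders add up
to $2s$, and each is at most $s+1$. By \eqref{tame}, the terms of degree at least
four give the error in \eqref{dE}, and the cubic terms with three frequencies
$\gtrsim M$ obey the stated bound. The quadratic part of $E$ is
$\frac12\|\Lambda^ku\|_2^2$, and \eqref{tame} bounds the rest of $E$. The factor
$|D|^{-1}$ in $\psi'$ is harmless, because $\eta_t=|D|(\psi+A)$.

Up to constants and the factor $\prod\fv(\xi_j)^{-1/2}$, the cubic terms of
\eqref{dE0} have the symbols
\[
\big((\tau_1+\tau_2)^k-\tau_1^k-\tau_2^k\big)\,\tau_3^{k+1}\;
\mathfrak l\big|_{\tau_3\to-\tau_1-\tau_2}
\qquad\text{and}\qquad\tau_1\tau_2^k\tau_3^k\,\mathfrak l .
\]
Both contain the factor $\tau_1\tau_2\tau_3$, which gives (S1). Now suppose that
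one frequency is $M\le N^{1/10}$ and the others are $\sim N$. If the low frequency
carries one of the powers $\tau_3^{k+1}$, $\tau_2^k$, $\tau_3^k$ standing outside
the bracket, the symbol is $O(N^{3s/2})$, and (S2) is trivial. Otherwise the
polynomial factor is $O(N^{2s})$ and $\mathfrak l=O(N^{3/2})$. When the high
frequencies have opposite signs, \eqref{lead} holds for both versions of
$\mathfrak l$. As $\prod\fv^{-1/2}=O(N^{-2})$, the symbol is $N^{2s-3/2}$ times an
admissible one. Relabelling the frequencies gives \eqref{dE}.
\end{proof}

\section{The dispersion relation at the trivial state}\label{s3}

This section is the only one that uses $\kappa<\sqrt3$ directly. We write
$r=|\xi|$ and $v_j=\iota_j\nabla\Lambda(\xi_j)$. With the third frequency fixed,
$\nabla_{\xi_i}\Phi=v_i-v_j$.

\begin{prop}[Geometry of the dispersion relation]\label{geo}
Let $0\le\kappa<\sqrt3$, and let all frequencies be nonzero.
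\begin{enumerate}
\item The function $\det\nabla^2\Lambda$ vanishes only in $1/4<r<1/\sqrt3$, and
its gradient is nonzero at its zeros. It is positive for $r\ge1/\sqrt3$.
\item The map $\nabla\Lambda$ has finite fibres. If
$\nabla\Lambda(\xi)=\nabla\Lambda(\xi')$ and $\xi\ne\xi'$, then
$|\xi||\xi'|<1/3$.
\item If $\Phi=0$ and $v_i=v_j$ with $i\ne j$, then $\iota_i=\iota_j$,
$\xi_i=\xi_j$ and $|\xi_i|=1/\sqrt2$.
\item There are no regular semialgebraic arcs $\xi(a)$, $\zeta(b)$ such that
$\Lambda(\xi(a)+\zeta(b))=A(a)+B(b)$ for some functions $A$, $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Set
\[
\sk(r)=\frac{1+3r^2}{2r}\ge\sqrt3,\qquad
\ell_\kappa(r)=\sqrt{r+r^3-\kappa r^2},\qquad
\pi_\kappa(r)=3r^4-4\kappa r^3+6r^2-1 .
\]
Then $\ell_\kappa'=r(\sk-\kappa)/\ell_\kappa>0$ and
$\ell_\kappa''=\pi_\kappa/(4\ell_\kappa^3)$. Also
$\pi_\kappa'=12r(r^2-\kappa r+1)>0$ and $\pi_\kappa(1/4)<0<\pi_\kappa(1/\sqrt3)$.

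\Part1{The Hessian}
Differentiating $\Lambda\nabla\Lambda=((\sk-\kappa)\xi^1,\sk\xi^2)$ gives, in
polar coordinates,
\begin{equation}\label{det}
4\Lambda^4\det\nabla^2\Lambda
=\sk\,\pi_\kappa(r)\cos^2\theta+(\sk-\kappa)\,\pi_0(r)\sin^2\theta .
\end{equation}
This locates the zeros. Suppose that the right-hand side and its
$\theta$-derivative both vanish. Then each of its two terms vanishes, so its
$r$-derivative is positive.

\Part2{Equal group velocities}
If $\nabla\Lambda(\xi)=(y_1,y_2)$, then
$\xi=\Lambda\cdot(y_1/(\sk-\kappa),y_2/\sk)$. In particular $y\ne0$, and $r$
determines $\xi$. Substituting in $\Lambda^2+\kappa(\xi^1)^2=(r+1/r)|\xi|^2$, we
find
\[
y_1^2G_\kappa(r)+y_2^2G_0(r)=1,\qquad
G_\kappa=(\ell_\kappa')^{-2}=\frac{2\sk-2r-\kappa}{(\sk-\kappa)^2}.
\]
The left-hand side is rational and vanishes at infinity, so there are finitely
many solutions $r$. The function $G_\kappa$ decreases strictly for
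$r\ge1/\sqrt3$. Since $\sk(r)=\sk(1/(3r))$, we also have
$G_\kappa(r)>G_\kappa(1/(3r))$ for $r<1/\sqrt3$. Hence $G_\kappa(r)>G_\kappa(r')$
whenever $r<r'$ and $rr'\ge1/3$. The same holds for $G_0$, and item 2 follows.

\Part3{Space-time resonances}
After relabelling, $\Phi=0$ reads
$\Lambda(\xi_1+\xi_2)=\Lambda(\xi_1)+\Lambda(\xi_2)$. The key identity is
\[
\Lambda(\xi)^2-\kappa(\xi^2)^2=\ell_\kappa(r)^2 .
\]
It says that $(\Lambda(\xi),\sqrt\kappa\,\xi^2)$ is a future timelike vector of
Minkowski length $\ell_\kappa(r)$. The reverse triangle inequality gives
$\ell_\kappa(r_3)\ge\ell_\kappa(r_1)+\ell_\kappa(r_2)$. Since $\ell_\kappa$ is
increasing, we get $r_3>\max(r_1,r_2)$ and
$\ell_\kappa(r_1+r_2)\ge\ell_\kappa(r_1)+\ell_\kappa(r_2)$. Put $X=r_1+r_2$ and
$P=r_1r_2$. Squaring twice, we obtain
\[
(9P-4)X^2+4\kappa(1-2P)X-4(1-P)^2\ge0 .
\]
If $P\le1/3$, this quadratic in $X$ has negative leading coefficient. Its
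discriminant is negative too, because
\[
(4-9P)(1-P)^2-3(1-2P)^2=1-5P+10P^2-9P^3\ge1/9\qquad(0\le P\le1/3).
\]
Hence $r_1r_2>1/3$, and so all three products $r_ir_j$ exceed $1/3$. By item 2,
equal velocities force $\xi_1=\xi_2$. Finally,
\begin{equation}\label{harm}
\Lambda(2\xi)^2-4\Lambda(\xi)^2=4r^3-2r
\end{equation}
vanishes only at $r=1/\sqrt2$.

\Part4{Sums of curves}
Suppose that such arcs exist. Then $A$ and $B$ are semialgebraic. After shrinking
the arcs, $(\xi,A)$ and $(\zeta,B)$ extend meromorphically to compact Riemann
surfaces. Consider the nonconstant functions $z_\pm=\xi^1\pm i\xi^2$ and
$y_\pm=-(\zeta^1\pm i\zeta^2)$. With $r=|\xi+\zeta|$ we have
\begin{equation}\label{transl}
r(1+r^2)=(A+B)^2+\kappa(\xi^1+\zeta^1)^2,\qquad r^2=(z_+-y_+)(z_--y_-).
\end{equation}
Thus $(z_+-y_+)(z_--y_-)$ is the square of a meromorphic function. For generic
$b$, both factors have only simple zeros in $a$, away from all poles. They must
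therefore have the same zeros. It follows that $(z_+,z_-)$ and $(y_+,y_-)$
describe the same complex curve, on which each coordinate determines the other. So
$\xi$ and $-\zeta$ lie on a common line or circle.

By \eqref{transl},
$\partial_a\partial_b(r+r^3)=2A'B'+2\kappa(\xi^1)'(\zeta^1)'$. On a line we may
take $r=|a-b|$. Then $A'(a)B'(b)$ is a nonconstant affine function of $a-b$,
which is impossible. On a circle we may take $r=2R|\sin\frac{a-b}2|$. Then the
left-hand side combines $\sin\frac{a-b}2$ and $\sin\frac{3(a-b)}2$ with nonzero
coefficients. It is a kernel of rank four, while the right-hand side has rank at
most two.
\end{proof}

We record three consequences. Let $\mathcal S_{ij}$ be a small fixed neighborhood
of the set in item 3.
\begin{itemize}
\item[(R1)] In $\mathcal S_{12}$ we have $|v_1-v_2|\sim|\xi_1-\xi_2|$ and
$|v_3-v_1|\sim|v_3-v_2|\sim1$. At fixed $\xi_3$, the Hessian of $\Phi$ is
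definite. By \eqref{harm}, $||\xi_3|-\sqrt2|\les|\Phi|+|\xi_1-\xi_2|^2$. The same
holds for the other pairs.
\item[(R2)] Outside $\mathcal S_{ij}$, if all frequencies have modulus in
$[\Theta^{-1},\Theta]$, then $|\Phi|+|v_i-v_j|\gtrsim\Theta^{-C}$. Indeed, the
minimum is a positive semialgebraic function of $\Theta$.
\item[(R3)] If $M_{\min}\jp{M_{\max}}\ll1$, then $1/\Phi=O(M_{\min}^{-1/2})$. For
$M_{\min}\ll M_{\max}$ use $|\nabla\Lambda|\les r^{-1/2}+r^{1/2}$. Otherwise use
the strict subadditivity of $|\xi|^{1/2}$.
\end{itemize}

The next lemma makes the qualitative statements above quantitative. The facts from
semialgebraic geometry that it uses can be found in \cite{BCR,YC}.

\begin{lemma}[Sublevel sets]\label{sub}
Let $E(y,\Theta,\theta)\subset\R^n$, with $\Theta\ge1$ and $0\le\theta\le1$, be a
semialgebraic family that increases with $\Theta$ and $\theta$. Assume that
$\{(y,\theta,x):x\in E(y,\Theta,\theta)\}$ is compact for each $\Theta$, and that
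$\dim E(y,\Theta,0)<d$ for all $y$, $\Theta$. Then every coordinate projection of
$E(y,\Theta,\theta)$ to $\R^d$ has measure $\les\Theta^C\theta^c$, uniformly in
$y$.
\end{lemma}

\begin{proof}
The sets have diameter $\les\Theta^C$. Let $R(\Theta,\theta)$ be the supremum over
$y$ of the radii of balls contained in the projection. By compactness, $R\to0$ as
$\theta\to0$. So, for small $a$, the supremum of the $\theta$ with
$R(1/a,\theta)\le a$ is a positive semialgebraic function of $a$. It is therefore
$\gtrsim a^C$, and monotonicity gives $R\les\Theta^C\theta^c$. The projection lies
within distance $R$ of its boundary. That boundary is contained in an algebraic
hypersurface of bounded degree, so the measure is $\les\Theta^CR$.
\end{proof}

\section{Dispersive toolkit}\label{s4}

In this section $\|f\|_\F,\|f'\|_\F\le1$, the number $T\ge T_0$ is large, and
$I_T=[T/2,2T]$. We call a term \emph{negligible} if repeated integration by parts
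makes it smaller than any power of $T$, with rapid decay in $x$.

We call a curve \emph{regular} if its length in every disc is bounded by a fixed
multiple of the radius. Lipschitz graphs and algebraic curves of bounded degree
are regular. Since
$|\widehat{f_L}|^2\les|\widehat{f_L}|^2*L^2\jp{L\,\cdot}^{-100}$, a regular curve
$\Gamma$ satisfies
\begin{equation}\label{trace}
\|\widehat{f_L}\|_{L^2(\Gamma)}\les L^{10\delta},\qquad
\|\widehat{f_L}\|_{L^2(\Gamma\setminus A_L^*)}\les L^{-\nu},\qquad
\|\widehat{f_L}\|_{L^4(\Gamma\cap\mathbb B)}\les1 .
\end{equation}
We shall often use the velocity scale
\begin{equation}\label{alpha}
\alpha=T^\delta\max(L/T,T^{-1/2}),\qquad\text{for which}\qquad
\frac{L+\alpha^{-1}}{T\alpha}\les T^{-\delta}.
\end{equation}

\subsection{Free waves}

\begin{prop}[Space-time bounds]\label{lin}
The wave $v=e^{-it\Lambda}P_{\les T^\delta}f$ satisfies
\[
\|v\|_{L^4(I_T;Z_T)}\les T^{-\frac14+C\delta},\qquad
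\|v\|_{L^2(I_T;Z)}\les T^{-c},\qquad
\|v\|_{L^\infty(I_T;Z)}\les T^{-\frac14+C\gamma}.
\]
\end{prop}

\begin{proof}
Cover the zero set of $\det\nabla^2\Lambda$ by finitely many small patches in
$\mathbb B$. By Proposition~\ref{geo} the Hessian has rank at least one, so after
a rotation $|\partial_1^2\Lambda|\sim1$ on each patch. By stationary phase, the
kernel of $e^{-it\Lambda}\dot P_M$ is $O(|t|^{-1/2}M^{7/4})$. Once the patches are
removed, it is $O(|t|^{-1}M^{3/2})$. Put $v_{M,L}=e^{-it\Lambda}\dot P_Mf_L$. Then
\[
\|v_{M,L}\|_\infty\les L^{10\delta}\min\big(ML^{-1/2},\,T^{-1/2}M^{7/4}L^{1/2}\big).
\]
Summing in $L$ and interpolating with $L^2$ gives the third estimate.

\Part1{The $L^4$ bound away from the patches}
We claim that
\begin{equation}\label{L4}
\|w^{3/10}\dot P_Mv\|_{L^4(I_T\times\R^2)}\les M^{1/5}T^{-\frac14+C\delta}.
\end{equation}
The wave $v_{M,L}$ is negligible for $|x|\gg T^{2\delta}(L+T/M)$. For
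$L\ge T^{1-2\delta}/M$, Bernstein's inequality bounds its $L^4_{t,x}$ norm by
$T^{1/4}M^{1/2}L^{-1/2+10\delta}$. For smaller $L$, and away from the patches, the
$L^{4/3}\to L^4$ decay gives $T^{-1/4}M^{3/4}L^{10\delta}$. After multiplication by
the weight, both bounds sum to \eqref{L4}.

\Part2{The $L^4$ bound on a patch}
Let $L\les T^{1-2\delta}$, and let $H$ be $\widehat{f_L}$ cut off to the patch. Cut
$H$ into strips on which $\partial_1\Lambda$ varies by $\alpha$. By \eqref{alpha},
the corresponding waves are, up to negligible errors, supported in boundedly
overlapping intervals of $x_1/t$. Expand the fourth power of each of them against
a smooth time cutoff, and use the arithmetic-geometric mean inequality. The fourth
power of the $L^4_{t,x}$ norm is then bounded, for any $n$, by
\[
\int|H(\xi)|^4\,T\jp{T\Psi}^{-n}\,d\xi\,d\xi'\,d\xi'',\qquad
\Psi=\Lambda(\xi)+\Lambda(\xi'+\xi''-\xi)-\Lambda(\xi')-\Lambda(\xi'').
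\]
The four frequencies lie within $O(\alpha)$ of the curve
$\{\partial_1\Lambda=z\}$, where $z=\partial_1\Lambda(\xi)$.

Write this curve as $(g_z(y),y)$, and put $\phi_z(y)=\Lambda(g_z(y),y)-zg_z(y)$.
Then
\[
\phi_z''=\det\nabla^2\Lambda/\partial_1^2\Lambda,\qquad\partial_z\phi_z=-g_z .
\]
Let $y$, $y+y_1$, $y+y_2$ be the second coordinates of $\xi$, $\xi'$, $\xi''$. Let
$\Box$ denote the second difference at $y$ with steps $y_1$, $y_2$. We have
$\Box g_z=O(\alpha)$ and $\Psi=\Box\phi_z+O(\alpha^2)$. In the first coordinates of
$\xi'$ and $\xi''$, the Hessian of $\Psi$ is nondegenerate, so integration in them
contributes $O(\log T)$. Since $T\alpha^2\ge T^{2\delta}$, it remains to bound
\[
J=\int|H(\xi)|^4\,\mathbf 1\{|\Box g_z|\les\alpha,\ |y_1y_2\,\mathsf d|\les\alpha^2\}
\,d\xi\,dy_1dy_2,\qquad
\mathsf d=\int_{[0,1]^2}\phi_z''(y+a_1y_1+a_2y_2)\,da .
\]
By Proposition~\ref{geo}, the gradient $(-g_z'',\phi_z''')$ of $\phi_z''$ in
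$(z,y)$ is nonzero and nearly constant on the patch.

Suppose $L\le T^{1/2}$. For fixed $y_1,y_2$, the level sets of $\mathsf d$ are
regular curves. The coarea formula and \eqref{trace} give
$J\les\int\min(1,\alpha^2/|y_1y_2|)\,dy_1dy_2\les T^{-1+3\delta}$.

Suppose $L\ge T^{1/2}$, and fix $\xi$. The region $|y_1y_2|\les\alpha$ has measure
$O(\alpha\log T)$. If $|g_z''|\sim1$, there is nothing else. If
$|\phi_z'''|\sim1$, the rest lies in $|\mathsf d|\les\alpha$, which has measure
$O(\alpha)$. Thus $J\les\alpha\log T\cdot L^{2\beta-1-2\nu}\les T^{-1+2\delta}$.
This proves \eqref{L4}, and with it the first estimate.

\Part3{The $L^2_t$ bound}
We first show that $\|\dot P_Mv\|_{L^2L^\infty}\les T^{-c}$. For $L\ge T^{3/4}$,
use the $L^4_tL^\infty_x$ Strichartz estimate that follows from the decay
$|t|^{-1/2}$. It gives $T^{1/4+C\delta}L^{-1/2+10\delta}$. For $L\le T^{3/4}$ and
away from the patches, the decay $|t|^{-1}$ gives $T^{-1/9}$.

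On a patch, $|v_{M,L}(t,x)|$ is at most the integral of $|H|$ over
$\{|\nabla\Lambda-x/t|\les\alpha\}$, up to a negligible term. This set has
horizontal sections of length $O(\alpha)$. By item 2 of Proposition~\ref{geo} and
Lemma~\ref{sub}, its projection on the vertical axis has length $O(\alpha^c)$. So
$|v_{M,L}|\les\min(\alpha^{1+c}L^\beta,\alpha^{(1+c)/2}L^{-1/2})$. For
$L\le T^{3/4}$ this gains a power of $T$ over $T^{-1/2}$, as required.

Interpolation with $L^2_x$ gives $\|\dot P_Mv\|_{L^2L^p}\les T^{-c}$. By
\eqref{L4} and Bernstein's inequality, we also have
$M^{-1/2}\|\dot P_Mv\|_{L^2L^p}\les M^{1/5-2/p}T^{C\delta}$. We use the first
bound for $M\ge T^{-c}$ and the second for $M\le T^{-c}$.
\end{proof}

\subsection{A localized wave acting on arbitrary waves}

Fix $\chi\in C_c^\infty((1/4,4))$ with $\chi=1$ on $[1/2,2]$. Fix also an even
cutoff $\chi_0\in C_c^\infty((-2,2))$ with $\chi_0=1$ on $[-1,1]$. For
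$\lambda\in\R$ let
\[
\T_a(H_1,H_2,H_3)=\int_{\xi_1+\xi_2+\xi_3=0}
T\hat\chi(T(\Phi-\lambda))\,a\prod_jH_j(\xi_j).
\]
This is the integral of the form with symbol $a$, evaluated on three free waves,
against $\chi(t/T)e^{it\lambda}$. All the bounds below are uniform in $\lambda$. A
\emph{resonant amplitude} is a function $a$ such that
\begin{equation}\label{resamp}
\operatorname{supp}a\subset\{T^{-2\delta}\les|\xi_j|\les T^\delta,\
|\Phi|\les T^{-\gamma}\},\qquad
|\nabla^na|\les_n\jp{\max|\xi_j|}^CT^{2\gamma n}.
\end{equation}

\begin{prop}[Trilinear estimates]\label{tri}
Let $\|H_2\|_2,\|H_3\|_2\le1$.
\begin{enumerate}
\item If $a$ is a resonant amplitude, then
$\sum_L|\T_a(\widehat{f_L},H_2,H_3)|\les T^{-c}$.
\item Let $N\gtrsim T^\delta$ and $\iota_2=-\iota_3$. For $M\le T^{\delta_0}$, let
$a_M=q_0\chi_0(\Phi/\mu_M)$ on the block $(M,N,N)$. Here $q_0=O(\jp M^C)$, and
$\mu_M$ is a small constant times $\min(M,1)^{1/2}$. Then
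$\sum_M|\T_{a_M}(\hat f,H_2,H_3)|\les N^{-1/2}T^{-\delta_0/2}$.
\end{enumerate}
\end{prop}

The main step is the following lemma. Let $\mathcal K_\Theta$ be the set where all
$|\xi_j|$ lie in $[\Theta^{-1},\Theta]$ and $|v_i-v_j|\ge\Theta^{-1}$ for all
$i\ne j$.

\begin{lemma}[Smoothing and $L^p$ improvement]\label{radon}
Let $T\ge1$, let $a$ be supported in $\mathcal K_\Theta$, and let $\vartheta$
satisfy $|\vartheta(y)|+|\int_{-\infty}^y\vartheta|\les\jp y^{-2}$. Then
\begin{equation}\label{smooth}
\Big|\int T\vartheta(T(\Phi-\lambda))\,a\,H_2H_3\Big|
\les\Theta^CT^{-c}\|a\|_{C^1}\|H_2\|_2\|H_3\|_2 .
\end{equation}
Moreover, there is $p_0=p_0(\kappa)\in(2,\infty)$ such that
\begin{equation}\label{improve}
\int_{\mathcal K_\Theta}T\jp{T(\Phi-\lambda)}^{-4}|H_1H_2H_3|
\les\Theta^C\|H_1\|_{p_0}\|H_2\|_2\|H_3\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
\Part1{Proof of \eqref{smooth}}
Write $\xi=\xi_2$, $\zeta=\xi_3$ and $\Phi_\xi(\zeta)=\Phi-\lambda$. The operator
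defined by the form, composed with its adjoint, has the Hermitian kernel
\[
K(\xi,\xi^*)=T^2\int\vartheta(T\Phi_\xi)\,\overline{\vartheta(T\Phi_{\xi^*})}\,
a(\xi,\zeta)\,\overline{a(\xi^*,\zeta)}\,d\zeta .
\]
Let $Y=\nabla^\perp\Phi_{\xi^*}/|\nabla\Phi_{\xi^*}|$ and
$\Xi=Y\cdot\nabla\Phi_\xi$. Split the integral with the cutoff
$\chi_0(\Xi/\theta)$. Where $|\Xi|\ge\theta$, integrate by parts once along $Y$,
using the primitive of $\vartheta$ and the identity $Y\cdot\nabla\Phi_{\xi^*}=0$.
This gives
\begin{equation}\label{TT}
|K|\les\|a\|_{C^1}^2\int T^2\jp{T\Phi_\xi}^{-2}\jp{T\Phi_{\xi^*}}^{-2}
\Big(\mathbf 1_{|\Xi|\le2\theta}+\frac{\Theta^C}{T\theta^2}\Big)d\zeta ,
\end{equation}
the integral being restricted to the support of the amplitudes. We integrate in
$\xi^*$ and use the coarea formula twice. This produces an average, over
$\lambda_1$ and $\lambda_2$, of integrals on the surfaces
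\[
\Sigma=\{(\zeta,\xi^*):\Phi(\xi,\zeta)=\lambda_1,\ \Phi(\xi^*,\zeta)=\lambda_2\},
\]
restricted to $\mathcal K_\Theta$. They have area $\les\Theta^C$.

We claim that $\{\Xi=0\}$ has dimension at most one in every such surface.
Otherwise $\Xi=0$ on an open piece, which we parametrize as
$(\zeta(b_1),\xi^*(b_1,b_2))$. The condition $\Xi=0$ means that
$\nabla_\zeta\Phi(\xi^*,\zeta)\cdot\zeta'=0$. Differentiating
$\Phi(\xi^*,\zeta)=\lambda_2$, we see that both partial derivatives of $\xi^*$ are
orthogonal to $\nabla_\xi\Phi(\xi^*,\zeta)\ne0$. So $\xi^*$ has rank one, and
locally it traces the same arc for every $b_1$. Then $\Phi$ is constant on a
product of two semialgebraic arcs. This contradicts item 4 of
Proposition~\ref{geo}.

The area of a semialgebraic surface of bounded complexity is controlled by the
areas of its coordinate projections. By Lemma~\ref{sub}, the set
$\Sigma\cap\{|\Xi|\le2\theta\}$ therefore has area $\les\Theta^C\theta^c$. Take
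$\theta=T^{-1/4}$ and apply Schur's test.

\Part2{Proof of \eqref{improve}}
Let $\vartheta(y)=\jp y^{-4}-\frac12\jp{y/2}^{-4}$, which has mean zero. Then
\[
T\jp{Ty}^{-4}=\jp y^{-4}+\sum_{2\le T'\le T}T'\vartheta(T'y).
\]
Insert a smooth cutoff that equals one on $\mathcal K_\Theta$ and is supported in
$\mathcal K_{2\Theta}$. The bilinear form in $H_2,H_3$ given by the term $T'$ has
norm $\les\Theta^C(T')^{-c}$ on $L^2\times L^2$, and $\les T'$ on $L^1\times L^1$.
By interpolation, the sum has norm $\les\Theta^C$ on $L^q\times L^q$ for some
$q\in(1,2)$. Define $p_0$ by $qp_0'=2$. Apply H\"older's inequality with exponents
$p_0$, $p_0'$ to $|H_1|$ and $|H_2H_3|$. The marginal of the measure in $\xi_1$ is
$O(\Theta^C)$, so \eqref{improve} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tri}]
\Part1{Moderate frequencies}
For $L\ge T^3$ the trivial bound $T^{1+C\delta}\|f_L\|_2$ suffices. Let $L\le T^3$,
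so that $\|\widehat{f_L}\|_\infty\le T^{90\beta}$. Choose $c_1$ small compared
with the exponent $c$ in \eqref{smooth}. Put $\Theta=T^{c_2}$ with
$c_2\ll c_1/p_0$.

First consider the part of $\mathcal S_{ij}$ where
$|\xi_i-\xi_j|\les\Theta^{-1}$. By (R1), the measure
$T|\hat\chi(T(\Phi-\lambda))|$ restricted to it has marginals $O(\Theta^{-1})$ in
$\xi_i$ and $\xi_j$, and $O(1)$ in the third frequency. Schur's test gives the
bound $T^{90\beta}\Theta^{-1/2}$.

By (R1) and (R2), the rest of $a$ is supported in $\mathcal K_{\Theta'}$ with
$\Theta'\sim\Theta$. For $L\le T^{c_1}$, apply \eqref{smooth} to
$a\widehat{f_L}$, using $\|\widehat{f_L}\|_{C^1}\les L^2$. For $L\ge T^{c_1}$,
apply \eqref{improve}, using
\[
\|\widehat{f_L}\|_{p_0}\les L^{30\beta-(1-20\delta)/p_0}\le L^{-1/(2p_0)} .
\]

\Part2{High frequencies}
On the support of $a_M$ we have $|v_1-v_2|,|v_1-v_3|\gtrsim N^{1/2}$. This is
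clear if $M\gg1/N$. If $M\les1/N$, then with $\xi_2$ or $\xi_3$ fixed,
$\xi_1\cdot\nabla_{\xi_1}\Phi=\Phi-\frac12\iota_1\Lambda(\xi_1)+O(M^{3/2})$, which
has size $M^{1/2}$. Schur's test therefore gives
\[
|\T_{a_M}(\widehat{f_L},H_2,H_3)|\les
\jp M^CN^{-1/2}\sup_\Gamma\|\widehat{f_L}\|_{L^1(\Gamma)} .
\]
Here $\Gamma$ runs over the level curves of $\Phi$ in $\xi_1$, inside the support,
with $\xi_2$ or $\xi_3$ fixed. They are regular and have length $O(M)$. If
$M\le T^{-\delta_0}$, then \eqref{trace} bounds the supremum by $M^{1/2}L^{-\nu}$,
which suffices.

Let $M\ge T^{-\delta_0}$. Then $\Gamma$ is $T^{C\delta_0}N^{-1/2}$-close in $C^1$
to the line through the origin orthogonal to the fixed high frequency. So it
crosses $A_L^*$ transversally, and \eqref{trace} gives
\[
\|\widehat{f_L}\|_{L^1(\Gamma)}\les L^{-\gamma/4+10\delta}+M^{1/2}L^{-\nu}.
\]
This suffices for $L\ge T^{\delta/100}$.

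For smaller $L$ we repeat the proof of \eqref{TT} with the amplitude
$a_M\widehat{f_L}$. Now $\Xi=Y\cdot\nabla(\Phi_\xi-\Phi_{\xi^*})$ is the difference
of the components along $Y$ of the two low-frequency velocities. Hence $\Xi$,
$\nabla\Xi$ and $\nabla Y$ are $O(T^{C\delta_0})$. The amplitudes and their
derivatives along $Y$ are $O(T^{C\delta_0}L^2)$. The two uses of the coarea formula
give a factor $N^{-1}$.

Fix $\xi$ and $\zeta$, and let $e=\zeta^\perp/|\zeta|$ and $\kappa'=\kappa(e^1)^2$.
Along the remaining curve,
\[
\Xi=\text{const}\pm\ell_{\kappa'}'(|\xi^*+\zeta|)+O(T^{C\delta_0}N^{-1/2}).
\]
The function $\ell_{\kappa'}''=\pi_{\kappa'}/(4\ell_{\kappa'}^3)$ has one zero, and
it is simple. With $\theta=T^{-\delta/3}$, the set $|\Xi|\le2\theta$ thus has
length $\les T^{C\delta_0}\theta^{1/2}$. The square of the norm of the form is
\[
\les N^{-1}T^{C\delta_0}L^4\big(\theta^{1/2}+T^{-1}\theta^{-2}\big)
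\les N^{-1}T^{-\delta/10}.\qedhere
\]
\end{proof}

\subsection{The interaction of two localized waves}

We first note a way to recover the $L^\infty$ terms of \eqref{F}. If
$\|g\|_2\les T^{-1/3}$ and $\|\hat g\|_p\les T^\theta$ with $\theta\ge0$, then
\begin{equation}\label{conv}
\|\widehat{g_L}\|_\infty\les\min(L^{2/p}T^\theta,LT^{-1/3})
\les T^{-2\delta}L^{4\theta+3\gamma}.
\end{equation}
To see this, distinguish $L\le T^{1/4}$ from $L\ge T^{1/4}$.

\begin{prop}[Bilinear estimate]\label{bil}
Let $a$ be a resonant amplitude, and define
\[
\hat g(-\xi_3)=\int T\hat\chi(T(\Phi-\lambda))\,a\,\hat f(\xi_1)\widehat{f'}(\xi_2)
\,d\xi_1 .
\]
Then $\|g\|_\F\les T^{-2\delta}$.
\end{prop}

\begin{proof}
Write $a=a^{\rm s}+a^{\rm r}$, where $a^{\rm s}$ is supported in $\mathcal S_{12}$
and $a^{\rm r}$ vanishes on a smaller neighborhood of the same set. By (R2),
$|v_1-v_2|\ge T^{-C\delta}$ on the support of $a^{\rm r}$. Consider the
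contribution of a pair $f_{L_1}$, $f'_{L_2}$. By symmetry we may assume
$L_1\le L_2=:L$. This contribution is negligible for $|x|\gg L+T^{1+2\delta}$.

\Part1{Distant inputs}
If $T^{1-\gamma}\le L\le T^3$, Proposition~\ref{tri} bounds its $L^2$ norm by
$T^{-c}L^{-1/2+10\delta}$. If $L\ge T^3$, it is $O(L^{-10})$ unless $L_1\sim L$,
and then it is at most $T^{1+C\delta}L^{-1+20\delta}$. In all cases the bound is
$\les T^{-2\nu}(L+T^{1+2\delta})^{-1/2-\nu}$. This is acceptable for both $L^2$
terms of \eqref{F}.

\Part2{The second harmonic}
Let $L\le T^{1-\gamma}$. Integration by parts in $\xi_1$ shows that the
contribution of $a^{\rm r}$ is negligible. By \eqref{alpha} and (R1), it also
restricts $a^{\rm s}$ to $|\xi_1-\xi_2|\les\alpha$. Call the result $g^{\rm s}$. By
(R1), its spectrum lies in $||\xi|-\sqrt2|\les T^{-\gamma}$. The marginal in
$\xi_3$ is bounded, so the Cauchy--Schwarz inequality gives
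\[
\|g^{\rm s}\|_2^2\les\int_{\mathcal S_{12}\cap\{|\xi_1-\xi_2|\les\alpha\}}
T\jp{T(\Phi-\lambda)}^{-2}\,|\widehat{f_{L_1}}(\xi_1)|^2\,
|\widehat{f'_{L}}(\xi_2)|^2\,d\xi_1d\xi_2 .
\]
If $L\le T^{1/2}$, fix $\xi_1-\xi_2$. In the remaining variable
$|\nabla\Phi|\sim1$, so the $L^4$ bound in \eqref{trace} gives $O(\alpha^2)$. If
$L\ge T^{1/2}$, fix $\xi_2$ and obtain $O(\alpha L^{2\beta-1-2\nu})$. Both bounds
are $\les T^{-1+2\delta}$.

The sum over $L_1,L_2$ therefore has $L^2$ norm $\les T^{-1/2+2\delta}$, which is
acceptable for the first term of \eqref{F}. For $L'\les T^{1+2\delta}$, its
spectrum lies in the middle half of $A_{L'}$. After localization to
$\jp x\sim L'$, its Fourier transform is thus $O((L')^{-10}T^{-1/3})$ in
$L^2(\R^2\setminus A_{L'})$. This is acceptable for the second term.

\Part3{The $L^\infty$ terms}
By Parts 1 and 2, the contributions of $a^{\rm r}$ and $a^{\rm s}$ are each
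$O(T^{-1/3})$ in $L^2$. Inputs with $L\ge T^3$ contribute $O(1)$ to
$\|\hat g\|_\infty$, by the Cauchy--Schwarz inequality. For the other inputs and
the amplitude $a^{\rm r}$, the coarea formula and \eqref{trace} give
$\|\hat g\|_\infty\les T^{C\delta}$. So \eqref{conv} applies with
$\theta=C\delta$.

For $a^{\rm s}$, both inputs lie in $\mathbb B$ and the marginal is bounded, so
$\|\hat g\|_\infty\les T^{6\beta}$. Then \eqref{conv} controls the last term of
\eqref{F}. This contribution has spectrum at positive distance from $\mathbb B$,
so the third term is controlled by its $L^2$ norm.
\end{proof}

\section{Normal form and propagation of the profile bounds}\label{s5}

Let $q$ be admissible and $T\ge T_0$. Using smooth cutoffs, write
\begin{equation}\label{split}
q=q^{\rm hi}+q^{\rm res}+\Phi\,q^{\rm nr}.
\end{equation}
Here $q^{\rm hi}$ is the part where $\max|\xi_j|\ge T^\delta$. The part
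$q^{\rm res}$ is cut off to the set in \eqref{resamp}, and is a resonant
amplitude. On the rest, either $|\Phi|\ge T^{-\gamma}$ or (R3) applies.

By (S1), on each block $q^{\rm nr}$ is an absolutely convergent superposition of
products of smooth dyadic multipliers in $\xi_1$, $\xi_2$, $\xi_3$, of total size
$\les T^{C\gamma}M_3^{1/2}$. The same is true of $q^{\rm res}$. These operators
therefore satisfy H\"older's inequality, with the weights used above and this
constant. Low input frequencies are summed by means of the norms $Z$ and $Z_T$, or
by Bernstein's inequality. Low output frequencies are summed by means of the
factor $M_3^{1/2}$ and Bernstein's inequality.

Apply \eqref{split} to the symbol of $\Q$, and let $\mathcal B_T$ be the bilinear
operator with symbol $iq^{\rm nr}$. Let $\chi_T$, $T\ge T_0$, be a dyadic
partition of unity on $[T_0,\infty)$ with $\operatorname{supp}\chi_T\subset I_T$.
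We define
\[
b=\sum_T\chi_T(t)\mathcal B_T(u,u),\qquad\tilde u=u-b,\qquad
f=e^{it\Lambda}\tilde u .
\]
For $t\in I_T$, the spectrum of $b$ lies in $|\xi|\les T^\delta$, and
\begin{equation}\label{b}
\begin{gathered}
\|b\|_Z\les T^{C\gamma}\|u\|_Z^2,\qquad
\|b\|_{Z_T}\les T^{C\gamma}\|u\|_Z\|u\|_{Z_T},\\
\|b\|_2+\||D|^{-1/2}b\|_2\les T^{C\gamma}\|u\|_Z\|u\|_{H^s}.
\end{gathered}
\end{equation}
From now on we enlarge $I_{T_0}$ to $[0,2T_0]$.

\begin{prop}[Improved profile bound]\label{disp}
Let $u$ be a solution on $[0,T^*]$ with data as in Theorem~\ref{main}, and let
$\ve\le\ve_1\ll1$. Assume that
\begin{equation}\label{boot}
\|u(t)\|_{H^s}+\jp t^{1/5}\|u(t)\|_Z\le\ve_1,\qquad
\Big\|\int_Je^{it\lambda}\partial_tf\,dt\Big\|_\F\le\ve_1T^{-\delta}
\end{equation}
for all $t\le T^*$, $\lambda\in\R$, $T\ge T_0$, and all intervals
$J\subset I_T\cap[0,T^*]$. Then
\begin{equation}\label{st}
\|u\|_{L^4(J;Z_T)}\les\ve_1T^{-\frac14+C\delta},\qquad
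\|u\|_{L^2(J;Z)}\les\ve_1T^{-c},\qquad
\Big\|\int_Je^{it\lambda}\partial_tf\,dt\Big\|_\F\les\ve_1^2T^{-\delta}.
\end{equation}
\end{prop}

\begin{proof}
We shall use the bound
\begin{equation}\label{prop}
\|w^\theta e^{it\Lambda}\dot P_Mh\|_2\les M^{-\theta/2}\jp M\,\|w^\theta h\|_2,
\qquad|t|\le4T,\quad0\le\theta\le3/5 .
\end{equation}
For $M\ge T^{-2}$ it follows by interpolation between $\theta=0$ and $\theta=1$.
For smaller $M$, the operator is dominated by the maximal function.

\Part1{Superposition of free waves}
Summing \eqref{boot} over $T$ gives $\|f(t)\|_\F\les\ve_1$. For $t\in J$, the
difference $f(t)-f(\inf J)$ is the convolution of $\mathbf 1_J\partial_tf$ with
$\mathbf 1_{[0,2T]}$. Mollify this last function at scale $T^{-200}$. Its Fourier
transform then has $L^1$ norm $O(\log T)$, and we obtain
\begin{equation}\label{super}
f(t)=\int e^{it\lambda}f^\lambda\,d\mathfrak m(\lambda)+e(t)\quad(t\in J),\qquad
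\|f^\lambda\|_\F\les\ve_1,\quad|\mathfrak m|\les\log T .
\end{equation}
The error $e$ is an average of increments of $f$ over intervals of length
$T^{-200}$. Hence $\|e\|_\F\les\ve_1$, and by the equation
$\|e\|_2\les\ve_1^2T^{-199}$. Interpolating,
$\|\jp x^{1/3}e\|_2\les\ve_1T^{-50}$.

In the same way, $\mathbf 1_J$ and $\mathbf 1_J\chi_{T'}$, for $T'\sim T$, are
superpositions of the functions $\chi(t/T)e^{it\lambda}$ when $T>T_0$. The total
mass is $O(\log T)$ and the error is $O(T^{-100})$ in $L^1_t$. These errors, and
$e$, are harmless in all the estimates below.

\Part2{Space-time bounds}
For $M\gg T^\delta$ we have $\dot P_Mu=\dot P_M\tilde u$. Interpolating
\eqref{prop} for $\theta=1/3$ with the $H^s$ bound gives
$\|w^{3/10}\dot P_Mu\|_4\les\ve_1M^{2-s/10}$. These frequencies are therefore
$O(\ve_1T^{-10})$ in $Z_T$ and in $Z$. Proposition~\ref{lin} and \eqref{super}
control the other frequencies of $\tilde u$. Finally, $b$ is absorbed by means of
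\eqref{b}, since $T^{C\gamma}\|u\|_Z\les\ve_1$. This proves the first two bounds
in \eqref{st}. The same interpolation then shows that
$P_{\gtrsim T^\delta}u=O(\ve_1T^{-10})$ in $Z_T$, whatever the implicit constant in
the cutoff.

\Part3{The remainder}
For $t\ge T_0$,
\[
\partial_tf=e^{it\Lambda}\Big(\sum_T\chi_T\Q_T^{\rm res}(\tilde u,\tilde u)
+\mathcal R\Big).
\]
The remainder $\mathcal R$ consists of three kinds of terms.
\begin{itemize}
\item Terms of degree at least three: $\mathcal C(u)$, $\mathcal B_T(\N,u)$,
$\mathcal B_T(u,\N)$, and the terms of $\Q_T^{\rm res}(u,u)$ that contain $b$.
\item The terms $\chi_T'\mathcal B_T(u,u)$, which carry a factor $T^{-1}$.
\item The terms $\Q_T^{\rm hi}(u,u)$, in which one input has frequency
$\gtrsim T^\delta$.
\end{itemize}
All of them have a factor $M^{1/2}$ at low output frequency $M$, which absorbs the
loss in \eqref{prop}. By \eqref{holder} and Part 2,
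\begin{align*}
\|w^{3/5}e^{it\Lambda}\mathcal R\|_{L^1(J;L^2)}
&\les T^{C\gamma}\|u\|_{L^4Z_T}^2\big(\|u\|_{L^2Z}+T^{-1/2}\big)+\ve_1^2T^{-5}
\les\ve_1^2T^{-\frac12-c},\\
\|\mathcal R\|_{L^1(J;L^{p'})}
&\les T^{C\gamma}\big(\ve_1T^{1/2}\|u\|_{L^4Z_T}^2+\ve_1^2\big)
\les\ve_1^2T^{C\gamma}.
\end{align*}
The first bound controls both $L^2$ terms of \eqref{F}, because $\nu\ll c$. The
Hausdorff--Young inequality and \eqref{conv} control the two $L^\infty$ terms,
because $\gamma\ll\beta$. On $I_{T_0}$ no decay in time is needed, and the same
weighted and $L^{p'}$ estimates apply to all of $\partial_tf$.

\Part4{The resonant term}
Insert \eqref{super} in both arguments of $\Q^{\rm res}_{T'}$, for $T'\sim T$, and
expand the time cutoff as in Part 1. By Proposition~\ref{bil}, the result has norm
$\les\ve_1^2T^{-2\delta}(\log T)^3$ in $\F$.
\end{proof}

\section{Energy estimates and proof of Theorem~\ref{main}}\label{s6}

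The remaining task is the following estimate.

\begin{prop}[Uniform Sobolev bound]\label{energy}
Under the assumptions of Proposition~\ref{disp},
$\|u(t)\|_{H^s}^2\les\ve^2+\ve_1^3$ on $[0,T^*]$.
\end{prop}

\subsection{A trilinear estimate with rough arguments}

Fix $T>T_0$ and an interval $J\subset I_T\cap[0,T^*]$. Put
$\mathcal D=\partial_t+i\Lambda$. For dyadic $\mu\ge1/T$, let $S_\mu$ be the smooth
projection to $|\tau+\Lambda(\xi)|\sim\mu$; the block $\mu=1/T$ includes all
smaller values. For a function $W$ on $\R\times\R^2$ with spectrum in the block
$N$, set
\[
\|W\|_{Y_N}=\sup_\mu\mu^{1/2}\|S_\mu W\|_{L^2L^2}+N^{3/4}\|W\|_{L^\infty L^2}.
\]

\begin{lemma}\label{Y}
Let $W_2$, $W_3$ have spectra in the blocks $N_2$, $N_3$, and let $q$ be
admissible. Assume that one of the following holds on the support of $q$:
\begin{itemize}
\item[(L)] all frequencies are at most $T^\delta$, and $|\xi_1|\les|\xi_2|$;
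\item[(H)] $N_2\sim N_3\gtrsim T^\delta$ and $|\xi_1|\le T^{\delta_0}$.
\end{itemize}
Then
\[
\Big|\int_Jq(u,W_2,W_3)\,dt\Big|\les\ve_1T^{-\delta_0/3}
\min\big(1,(T/N_3)^{1/2}\big)\|W_2\|_{Y_{N_2}}\|W_3\|_{Y_{N_3}} .
\]
\end{lemma}

\begin{proof}
Normalize the two $Y$ norms to one. Put $N=N_3$ in case (H) and $N=1$ in case (L).
Then $\|W_j\|_{L^\infty L^2}\les N^{-3/4}$. We say that a symbol has \emph{size}
$B$ if its form is bounded by $T^{C\gamma}B$ on $Z\times L^2\times L^2$. By (S1)
and (S2), $q$ has size $N$. If $N\ge T$, this already gives the bound
$T^{C\gamma}(T/N)^{1/2}\|u\|_{L^2Z}$, and \eqref{st} concludes. So let $N\le T$.

\Part1{High modulations}
Let $W_j^{\rm lo}=\sum_{\mu\le N^{1/2}}S_\mu W_j$. Then
\[
\|W_j-W_j^{\rm lo}\|_{L^2L^2}\les N^{-1/4},\qquad
\|\mathcal DW_j^{\rm lo}\|_{L^2L^2}\les N^{1/4},\qquad
\|W_j^{\rm lo}\|_{L^\infty L^2}\les N^{-3/4}.
\]
Replacing $W_j$ by $W_j^{\rm lo}$ costs
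$T^{C\gamma}N\cdot N^{-1/4}N^{-3/4}\|u\|_{L^2Z}\les\ve_1T^{-c}$.

\Part2{Nonresonant interactions}
We write $q=q^{\rm res}+\Phi q^{\rm nr}$, with both symbols of size $N^{1/2}$. In
case (L) this is \eqref{split}. In case (H) we take, on each block,
\[
q^{\rm res}=N^{1/2}q_0\,\chi_0(\Phi/\mu_M),\qquad
q^{\rm nr}=N^{1/2}\Big(q_1+q_0\frac{1-\chi_0(\Phi/\mu_M)}{\Phi}\Big).
\]
To check the sizes, write $\chi_0(\Phi/\mu_M)$ and
$\mu_M(1-\chi_0(\Phi/\mu_M))/\Phi$ as integrals of $e^{iy\Phi/\mu_M}$ against
bounded, rapidly decreasing functions of $y$. The operator $e^{iy\Lambda/\mu_M}$ is
unitary on $L^2$. On the block $M$ it has norm $\les\jp y^3\jp M^C$ on $L^\infty$.
The loss $M^{-1/2}$ is built into $Z$.

We now integrate by parts in time. For any symbol $a$,
\[
\frac d{dt}a(u_1,u_2,u_3)=-i(\Phi a)(u_1,u_2,u_3)
+a(\mathcal Du_1,u_2,u_3)+a(u_1,\mathcal Du_2,u_3)+a(u_1,u_2,\mathcal Du_3).
\]
By \eqref{holder}, $\|P_{\les T^\delta}\mathcal Du\|_Z\les T^{C\delta}\|u\|_Z^2$.
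The contribution of $\Phi q^{\rm nr}$ is therefore at most
\[
T^{C\gamma}N^{1/2}\Big(N^{-3/2}\big(\|u\|_{L^\infty Z}+\|u\|_{L^2Z}^2\big)
+N^{1/4-3/4}\|u\|_{L^2Z}\Big)\les\ve_1T^{-c}.
\]

\Part3{Resonant interactions}
Write $u=\tilde u+b$. By \eqref{b} and \eqref{st},
$\|b\|_{L^1Z}\les\ve_1^2T^{-c}$, which handles $b$. For $\tilde u$ and for
$\mathbf 1_J$, use Part 1 of the proof of Proposition~\ref{disp}. By the
Cauchy--Schwarz inequality on each modulation block,
\[
W_j^{\rm lo}=\int e^{it\lambda}e^{-it\Lambda}W_j^\lambda\,d\lambda,\qquad
\int\|W_j^\lambda\|_2\,d\lambda\les\log T .
\]
We are thus reduced to the forms $\T_a$, at the cost of a factor $(\log T)^4$.
Proposition~\ref{tri} bounds them by $\ve_1T^{-c}$ in case (L), and by
$\ve_1N^{1/2}\cdot N^{-1/2}T^{-\delta_0/2}$ in case (H).
\end{proof}

\subsection{Proof of Proposition~\ref{energy}}

\Part1{The modulation norm of the solution}
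Let $W_N=\mathbf 1_JP_Nu$ and $y=\sup_NN^{s-3/4}\|W_N\|_{Y_N}$. We claim that
$y\les\ve_1$. The $L^\infty L^2$ norm and the block $\mu=1/T$ are controlled by
\eqref{boot}. For $\mu>1/T$,
\[
\mu\|S_\mu W_N\|_{L^2L^2}^2=|\jp{\mathcal DW_N,W'}|,\qquad
W'=\mu\mathcal D^{-1}S_\mu^2W_N .
\]
On profiles, the map $W_N\mapsto W'$ is a convolution in time with a kernel bounded
in $L^1$. It is therefore bounded on $Y_N$ and on $L^\infty L^2$.

The distribution $\mathcal DW_N$ is $\mathbf 1_JP_N\N$ plus two Dirac masses at the
endpoints of $J$. The Dirac masses contribute $O(\ve_1^2N^{-2s})$. By \eqref{tame}
and \eqref{st}, $\|P_N\mathcal C\|_{L^1L^2}\les\ve_1^3N^{3/2-s}$.

In $\Q$, order the inputs so that $|\xi_1|\les|\xi_2|$. Since
$\|P_{\gtrsim T^{\delta_0}}u\|_Z\les\ve_1T^{-10}$, the terms with
$|\xi_1|\gtrsim T^{\delta_0}$ are $O(\ve_1^2N^{3/2-s})$ in $L^1L^2$. Every other
term falls under (L) or (H), with $W_2=W_{N_2}$, $N_2\gtrsim N$, and $W_3=W'$.
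Multiplying by $N^{2s-3/2}$ and using Lemma~\ref{Y}, we find
\[
y^2\les\ve_1^2+\ve_1y^2 .
\]
For $N\ge T$ the proof of Lemma~\ref{Y} uses only the $L^\infty L^2$ norms. The
same computation therefore shows that $y$ is finite, and the claim follows.

\Part2{The energy increment}
Integrate \eqref{dE} over $J$. By \eqref{st}, the error term contributes
$O(\ve_1^4T^{-c})$. The terms with $|\xi_1|\gtrsim T^{\delta_0}$ contribute
$O(\ve_1^3T^{-9})$. By Lemma~\ref{Y}, the remaining terms are at most
\[
\sum_N\ve_1T^{-\delta_0/3}\min\big(1,(T/N)^{1/2}\big)\,y^2
\les\ve_1^3T^{-\delta_0/4}.
\]
On $I_{T_0}$ we have simply $|dE/dt|\les\ve_1^3$. Summing over $T$ gives
$\|\Lambda^ku(t)\|_2^2\les\ve^2+\ve_1^3$. By \eqref{b} and \eqref{st},
$\|u\|_2\le\|f\|_2+\|b\|_2\les\ve+\ve_1^2$. Since
$1+\Lambda^k\sim\jp\xi^s$, the proposition follows.\qed

\subsection{Proof of Theorem~\ref{main}}

\Part1{Persistence of localization}
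By Hardy's inequality, $\|\psi(0)\|_2\les\|\jp xu_0\|_2$, so Theorem~\ref{local}
provides a local solution. The weighted estimates of Section~\ref{s2}, and
\eqref{prop} on bounded time intervals, hold uniformly for the truncated weights
$w_R=\min(\jp x,R)$. Together with interpolation, they give
\[
\|w_R^{3/5}\jp D^2|D|^{-1/2}\N\|_2\les\|w_R^{3/5}\jp D^{-1}u\|_2\,\|u\|_{H^s}.
\]
We apply Duhamel's formula and Gronwall's lemma, and let $R\to\infty$. This shows
that $\jp x^{3/5}\jp D^{-1}u$ is locally bounded in $L^2$, as long as $u$ stays
small in $H^s$. Hence $\|u\|_{Z_T}$ and $\|\partial_tf\|_\F$ are locally bounded.
In particular, the quantities in \eqref{boot} depend continuously on $T^*$.

\Part2{The bootstrap}
Take $\ve_1=K_0\ve$ with $K_0$ large, and assume \eqref{boot} on $[0,T^*]$.
Proposition~\ref{disp} improves the second inequality there.
Proposition~\ref{energy} gives $\|u\|_{H^s}\les\ve+\ve_1^{3/2}$. The
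representation \eqref{super} now holds with $\|f^\lambda\|_\F\les\ve+\ve_1^2$. By
Proposition~\ref{lin}, \eqref{b} and the improved $H^s$ bound,
\[
\jp t^{1/5}\|u(t)\|_Z\les\ve+\ve_1^{3/2}.
\]
So, for $K_0$ large and then $\ve$ small, \eqref{boot} holds with $\ve_1/2$ in
place of $\ve_1$.

To continue the solution we also need $\psi$ to be small in $L^2$. For $M\le1/2$,
the definition \eqref{F} gives
$\|\dot P_Mf_L\|_2\les\ve_1\min(ML^\beta,L^{-1/2})$. This is summable against
$M^{-1/2}$ in both $M$ and $L$. With \eqref{b}, we get $\|\psi\|_2\les\ve_1$. Thus
$(\eta,\psi)$ stays $O(\ve)$ in $H^{s+1}\times H^{s+1/2}$, and
Theorem~\ref{local} extends the solution to all $t\ge0$.

\Part3{Conclusion}
The bounds in Theorem~\ref{main} follow from \eqref{boot} and \eqref{st}, because
$Z\subset W^{2,\infty}$. By \eqref{st}, $f(t)$ converges in $\F$, hence in $L^2$.
By \eqref{b}, $b(t)\to0$ in $L^2$. The uniform $H^s$ bound then gives convergence
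of $e^{it\Lambda}u$ in every $H^{s'}$ with $s'<s$, to a limit in $H^s$. Negative
times are treated by the symmetry $(t,\psi,V^\pm)\mapsto(-t,-\psi,-V^\pm)$.\qed

{\footnotesize
\begin{thebibliography}{99}
\bibitem{Ambrose} D.~M. Ambrose. Well-posedness of vortex sheets with surface
tension. \emph{SIAM J. Math. Anal.} 35 (2003).
\bibitem{AM} D.~M. Ambrose and N. Masmoudi. Well-posedness of 3D vortex sheets
with surface tension. \emph{Commun. Math. Sci.} 5 (2007).
\bibitem{BB} T.~B. Benjamin and T.~J. Bridges. Reappraisal of the
Kelvin--Helmholtz problem. Part 1. Hamiltonian structure. \emph{J. Fluid Mech.}
333 (1997).
\bibitem{BG} F. Bernicot and P. Germain. Bilinear dispersive estimates via
space-time resonances, part II: dimensions 2 and 3. arXiv:1310.3659.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy. \emph{Real Algebraic Geometry}.
Springer, 1998.
\bibitem{Bourgain} J. Bourgain. Fourier transform restriction phenomena for
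certain lattice subsets and applications to nonlinear evolution equations.
\emph{Geom. Funct. Anal.} 3 (1993).
\bibitem{CO} R.~E. Caflisch and O.~F. Orellana. Singular solutions and
ill-posedness for the evolution of vortex sheets. \emph{SIAM J. Math. Anal.} 20
(1989).
\bibitem{CCS} C.-H.~A. Cheng, D. Coutand and S. Shkoller. On the motion of vortex
sheets with surface tension in three-dimensional Euler equations with vorticity.
\emph{Comm. Pure Appl. Math.} 61 (2008).
\bibitem{CNSW} M. Christ, A. Nagel, E.~M. Stein and S. Wainger. Singular and
maximal Radon transforms: analysis and geometry. \emph{Ann. of Math.} 150 (1999).
\bibitem{DIPP} Y. Deng, A.~D. Ionescu, B. Pausader and F. Pusateri. Global
solutions of the gravity-capillary water-wave system in three dimensions.
\emph{Acta Math.} 219 (2017).
\bibitem{DR} J. Duchon and R. Robert. Global vortex sheet solutions of Euler
equations in the plane. \emph{J. Differential Equations} 73 (1988).
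\bibitem{GMS1} P. Germain, N. Masmoudi and J. Shatah. Global solutions for the
gravity water waves equation in dimension 3. \emph{Ann. of Math.} 175 (2012).
\bibitem{GMS2} P. Germain, N. Masmoudi and J. Shatah. Global existence for
capillary water waves. \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{IPT} M. Ifrim, B. Pineau and D. Tataru. Rough global solutions for 3D
gravity waves with nonlocalized data. arXiv:2611.36584.
\bibitem{IP} A.~D. Ionescu and F. Pusateri. Recent advances on the global
regularity for irrotational water waves. \emph{Philos. Trans. Roy. Soc. A} 376
(2018).
\bibitem{Lannes} D. Lannes. A stability criterion for two-fluid interfaces and
applications. \emph{Arch. Ration. Mech. Anal.} 208 (2013).
\bibitem{LRS} X. Li, E. Roulley and S. Scrobogna. Singular contour dynamics and
paradifferential reduction. arXiv preprint, October 2026.
\bibitem{MRS} F. Murgante, E. Roulley and S. Scrobogna. Long-time dynamics for the
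Kelvin--Helmholtz equations close to circular vortex sheets. arXiv:2504.16861.
\bibitem{Shatah} J. Shatah. Normal forms and quadratic nonlinear Klein--Gordon
equations. \emph{Comm. Pure Appl. Math.} 38 (1985).
\bibitem{SZ} J. Shatah and C. Zeng. Local well-posedness for fluid interface
problems. \emph{Arch. Ration. Mech. Anal.} 199 (2011).
\bibitem{Kelvin} W. Thomson (Lord Kelvin). Hydrokinetic solutions and
observations. \emph{Philos. Mag.} 42 (1871).
\bibitem{Wu} S. Wu. Global wellposedness of the 3-D full water wave problem.
\emph{Invent. Math.} 184 (2011).
\bibitem{YC} Y. Yomdin and G. Comte. \emph{Tame Geometry with Application in
Smooth Analysis}. Lecture Notes in Math. 1834, Springer, 2004.
\bibitem{Zakharov} V.~E. Zakharov. Stability of periodic waves of finite amplitude
on the surface of a deep fluid. \emph{J. Appl. Mech. Tech. Phys.} 9 (1968).
\end{thebibliography}}

\end{document}
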